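# Cluster Monomials and Simple Modules for Quantum Affinizations of Quantum Kac–Moody Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hernandez and Leclerc conjectured that, in the cluster algebra behind the T-system of a quantum affine algebra, every cluster monomial is the class of a simple module. We prove this statement for quantum affinizations of Kac–Moody algebras. For every symmetrizable generalized Cartan matrix, each cluster monomial is the $q$-character of a finite-dimensional real simple module over a shifted quantum affinization. For a class of matrices containing all tamely laced ones, the Hernandez–Leclerc subring of the Grothendieck ring of integrable modules is a cluster algebra, and all its cluster monomials are classes of simple modules. The proof uses neither $R$-matrices nor perverse sheaves.

## 1 Introduction

T-systems are three-term relations among Kirillov–Reshetikhin modules. Hernandez [H2] obtained them for the quantum affinizations of tamely laced Kac–Moody algebras. Kuniba, Nakanishi and Suzuki [KNS] showed that they describe the Grothendieck ring. Their restricted versions were identified with particular exchange relations in cluster algebras [KNS, Nk]. This leaves open the meaning of all the other cluster variables and exchange relations.

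For quantum affine algebras, Hernandez and Leclerc [HL1, HL2] conjectured that all cluster monomials are classes of simple modules. This was proved by Qin [Q] in types ADE, and by Kashiwara, Kim, Oh and Park [KKOP] in all finite types, building on [KKKO]. See [H3] for the version for shifted algebras. Beyond finite type, the known results use graded quiver varieties and concern symmetric Cartan matrices [Nj, KQ, Q]. See [S] for a recent application to quantum toroidal algebras.

Here we treat all symmetrizable generalized Cartan matrices, tamely laced or not. We prove that every cluster monomial is the $q$-character of a real simple module over a shifted quantum affinization. Under a condition weaker than being tamely laced, we also prove the corresponding statement for integrable modules. This covers the quantum toroidal algebras of all types except $A_1^{(1)}$.

The proof combines two properties of simple $q$-characters. Their products expand positively, and their Newton polytopes are bounded by those of representations of quivers with potential. We show that these properties force the cluster monomials to be simple.

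Several ingredients are adapted from earlier work. The description of simple modules by residues is due to Neguț [Ne1] and Hernandez–Neguț [HN]. The deformation used for positivity is Hernandez's fusion procedure [H1, H2]. Framed quiver moduli with potential were related to these modules by Varagnolo–Vasserot [VV] and Neguț [Ne2], whose papers are the closest precedents of Section 4. We prove these ingredients in the forms we need.

Section 2 fixes the notation. Section 3 expresses multiplicities in $q$-characters as ranks of bilinear forms, and Section 4 proves a vanishing theorem for them (Theorem 4.1). Section 5 contains the main result (Theorems 5.3 and 5.4). Section 6 applies it to integrable modules and T-systems (Theorem 6.2).

## 2 Quantum affinizations and their simple modules

### 2.1 Quantum affinizations

Let $C=(C_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, where $I$ is a finite set of integers. Choose positive integers $d_i$ such that $B_{ij}=d_iC_{ij}$ is symmetric. Fix $q\in\mathbb C^\times$, not a root of unity, and put $q_i=q^{d_i}$.

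We use the presentation of $U_q(\hat{\mathfrak g})$ in [KNS, Section 2]. It has currents $x_i^\pm(z)=\sum_r x^\pm_{i,r}z^r$ and commuting currents $\phi_i^\pm(z)=\sum_r\phi^\pm_{i,r}z^r$. They satisfy, for $\varepsilon=\pm$,
$$
\phi_i^\varepsilon(z)x_j^\pm(w)=\frac{q^{\pm B_{ij}}w-z}{w-q^{\pm B_{ij}}z}\,x_j^\pm(w)\phi_i^\varepsilon(z),\qquad
[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\frac{\phi^+_{i,r+s}-\phi^-_{i,r+s}}{q_i-q_i^{-1}}. \tag{2.1}
$$
The *shifted* quantum affinizations also satisfy (2.1). The difference is that $\phi_i^-(z)$ is a power series in $z^{-1}$ multiplied by a prescribed power of $z$.

Let $\Psi=(\Psi_i(z))_{i\in I}$ be rational functions that are regular and nonzero at $z=0$. For the appropriate shift there is a simple module $L(\Psi)$ generated by a vector $v$ with
$$
x^+_{i,r}v=0,\qquad \phi_i^\pm(z)v=\Psi_i(z)v,
$$
where $\Psi_i$ is expanded in $z^{\pm1}$ [H1, HN].

The module $L(\Psi)$ is spanned by the vectors $x^-_{i_n,r_n}\cdots x^-_{i_1,r_1}v$ and is graded by $n$. A vector of degree $n$ is zero if and only if every product of $n$ generators $x^+_{i,r}$ kills it. In Sections 3–5 we use only these facts and (2.1).

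### 2.2 The Hernandez–Leclerc quiver

**Definition 2.1** (cf. [HL2]). The quiver $\Gamma$ has vertex set $I\times\mathbb Z$, and one arrow
$$
(i,r)\to(j,r+B_{ij})
$$
whenever $B_{ij}\ne0$. We write $\nu(k,l)$ for the number of arrows $k\to l$.

The quiver $\Gamma$ has no loops or 2-cycles. Attach a variable $\xi_k$ to each vertex $k$.

For a finitely supported $g:I\times\mathbb Z\to\mathbb Z$, we identify the monomial $\xi^g$ with the $\ell$-weight
$$
\Psi^g_i(z)=\prod_r(1-q^rz)^{g_{i,r}},
$$
and we put $L(g)=L(\Psi^g)$. Multiplying the $\Psi_i$ by nonzero constants changes none of the multiplicities below, so we read $\ell$-weights modulo constants. The usual monomials of $q$-character theory are then
$$
Y_{i,s}=\frac{\xi_{i,s-d_i}}{\xi_{i,s+d_i}},\qquad
A_k^{-1}=\frac{\prod_{k\to l}\xi_l}{\prod_{l\to k}\xi_l}. \tag{2.2}
$$

A *dimension vector* is a finitely supported map $e:I\times\mathbb Z\to\mathbb Z_{\ge0}$. We define $\Omega e$ by $\xi^{\Omega e}=\prod_kA_k^{-e_k}$.

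## 3 Multiplicities in $q$-characters

### 3.1 A bilinear form

Let $e$ be a dimension vector with $\sum_k e_k=n$. A *word of content $e$* is a sequence $\mathbf k=(k_1,\dots,k_n)$ in which each vertex $k$ occurs $e_k$ times. Put
$$
\Delta_{\mathbf k}=\prod_{t<s}(u_t-u_s)^{\nu(k_t,k_s)},\qquad
\Delta'_{\mathbf k}=\prod_{t<s}(u_s-u_t)^{\nu(k_s,k_t)}.
$$
For a permutation $\sigma$, let $\sigma f=f(u_{\sigma(1)},\dots,u_{\sigma(n)})$. Let $\operatorname{Res}$ denote the coefficient of $(u_1\cdots u_n)^{-1}$ in the expansion for $|u_1|\ll\dots\ll|u_n|$.

**Definition 3.1.** Let $\mathcal P_e=\bigoplus_{\mathbf k}\mathbb C[u_1,\dots,u_n]$, where $\mathbf k$ runs over the words of content $e$. Define a bilinear form on $\mathcal P_e$ by
$$
\beta_g\big((\mathbf l,h),(\mathbf k,f)\big)=\operatorname{Res}\ \frac{h\prod_su_s^{g_{l_s}}}{\Delta'_{\mathbf l}}\sum_{\sigma:\ l_{\sigma(s)}=k_s}\operatorname{sgn}(\sigma)\,\sigma(f\Delta_{\mathbf k}). \tag{3.1}
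$$
Its rank is denoted by $N_{g,e}$.

**Remark 3.2.**

1. By homogeneity, monomials $h$ or $f$ of degree greater than $\binom n2+n\max|g_k|$ do not contribute. Thus $N_{g,e}$ is finite, and $h,f$ may be taken to be power series.

2. Take the residues in the order $u_n,\dots,u_1$. The result is zero unless, for each $s$, either $g_{l_s}<0$ or there is an arrow $l_s\to l_t$ with $t<s$. So for fixed $g$ and $n$ only finitely many $N_{g,e}$ are nonzero.

3. The number $N_{g,e}$ depends only on the restriction of $g$ to the support of $e$.

4. Suppose that $e$ is supported at one vertex $k$. Then $\beta_g$ gives the $n$th exterior power of the form $\operatorname{Res}(hfu^{g_k})$ on $\mathbb C[u]$. Hence $N_{g,e}=\binom{\max(-g_k,0)}{n}$.

The next statement is a version of the residue formulas of [Ne1, HN].

**Proposition 3.3.** *There is a decomposition $L(g)=\bigoplus_eL(g)_e$ such that $\dim L(g)_e=N_{g,e}$, and the currents $\phi_i^\pm(z)$ have the single $\ell$-weight $\xi^{g+\Omega e}$ on $L(g)_e$.*

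*Proof.* *Step 1.* Let $\Psi$ be any $\ell$-weight as in Section 2.1. Put
$$
\mathcal F=\bigoplus_n\mathcal F_n,\qquad \mathcal F_n=\bigoplus_{\mathbf i\in I^n}\mathbb C[w_1^{\pm1},\dots,w_n^{\pm1}].
$$
Write $[\mathbf i,f]$ for $f$ in the summand $\mathbf i$. We map $\mathcal F$ onto $L(\Psi)$ by
$$
[\mathbf i,w_1^{r_1}\cdots w_n^{r_n}]\mapsto x^-_{i_n,r_n}\cdots x^-_{i_1,r_1}v.
$$
Set
$$
\psi_j(w)=\Psi_j(w^{-1}),\qquad \gamma_{ij}(w,w')=\frac{q^{-B_{ij}}w-w'}{w-q^{-B_{ij}}w'}.
$$
For a rational function $\Phi(w)$, let $R_w\Phi$ be the sum of the residues of $\Phi\,dw/w$ on $\mathbb C^\times$. Then $R_w(w^r\Phi)$ is the coefficient of $z^r$ in the expansion of $\Phi(z^{-1})$ at $0$ minus that in its expansion at $\infty$. Therefore (2.1) gives
$$
\phi_j^\pm(z)[\mathbf i,f]=\Big[\mathbf i,\ f\,\psi_j(z^{-1})\prod_t\gamma_{ji_t}(z^{-1},w_t)\Big], \tag{3.2}
$$
$$
(q_j-q_j^{-1})\,x^+_{j,r}[\mathbf i,f]=\sum_{s:\,i_s=j}\Big[\mathbf i\setminus s,\ R_{w_s}\Big(w_s^rf\,\psi_j(w_s)\prod_{t<s}\gamma_{ji_t}(w_s,w_t)\Big)\Big]. \tag{3.3}
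$$
Here $\mathbf i\setminus s$ is $\mathbf i$ with the $s$th letter deleted, and the remaining variables are renumbered.

Together with $x^-_{j,r}[\mathbf i,f]=[(\mathbf i,j),fw_{n+1}^r]$, these formulas define operators on $\mathcal F$ that satisfy (2.1). We also let $p_{i,r}$ ($i\in I$, $r\in\mathbb Z$) act on $\mathcal F$ as multiplication by $\sum_{s:\,i_s=i}w_s^r$.

*Step 2.* Define a bilinear form $\mathcal B$ on $\mathcal F_n$ by
$$
\mathcal B\big([\mathbf j,w_1^{r_1}\cdots w_n^{r_n}],[\mathbf i,f]\big)=x^+_{j_1,r_1}\cdots x^+_{j_n,r_n}[\mathbf i,f]\in\mathcal F_0=\mathbb C.
$$
By Section 2.1, $L(\Psi)$ is the quotient of $\mathcal F$ by the right radical of $\mathcal B$.

Apply (3.3) $n$ times, and call $w_s$ the variable removed by $x^+_{j_s,r_s}$. The terms are indexed by the permutations $\sigma$ with $j_{\sigma(s)}=i_s$. The term $\sigma$ has a factor $\gamma_{i_si_t}(w_{\sigma(s)},w_{\sigma(t)})$ for each $t<s$ with $\sigma(t)<\sigma(s)$.

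Put $\theta_{ij}(w,w')=w-q^{-B_{ij}}w'$ if $B_{ij}\neq0$, and $\theta_{ij}=\operatorname{sgn}(j-i)$ otherwise. Then $\gamma_{ij}(w,w')=-\theta_{ji}(w',w)/\theta_{ij}(w,w')$. So, up to a nonzero constant depending only on $\mathbf j$, the value $\mathcal B([\mathbf j,h],[\mathbf i,f])$ is
$$
R_{w_1}\cdots R_{w_n}\ \frac{h\prod_s\psi_{j_s}(w_s)}{\prod_{t<s}\theta_{j_sj_t}(w_s,w_t)}\sum_\sigma\operatorname{sgn}(\sigma)\,\sigma\Big(f\prod_{t<s}\theta_{i_ti_s}(w_t,w_s)\Big). \tag{3.4}
$$

*Step 3.* Let $\Psi=\Psi^g$. Compute (3.4) by integrating each $w_s$ over small circles around points $q^{r_s}$, with radii increasing rapidly with $s$. This gives a finite sum over the words $\mathbf l$ with $l_s=(j_s,r_s)$. In the term $(\mathbf l,\sigma)$, the function $f$ is expanded at the point given by the word $\mathbf k$ with $k_s=l_{\sigma(s)}$.

Substitute $w_s=q^{r_s}\exp(u_s)$. Each factor in (3.4) becomes the corresponding factor in (3.1) times an invertible power series. The invertible series outside the sum depend only on $\mathbf l$, and we absorb them into $h$. Those inside $\sigma(\cdot)$ depend only on $\mathbf k$, and we absorb them into $f$.

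Finite jets of a Laurent polynomial at distinct points can be prescribed independently. Hence, modulo radicals, $\mathcal B$ is the direct sum of the forms $\beta_g$ on the spaces $\mathcal P_e$. Let $L(g)_e$ be the corresponding summand of $L(g)$.

The operator $p_{i,r}$ acts on $L(g)_e$ with the single eigenvalue $\sum_ae_{i,a}q^{ar}$. These eigenvalues determine $e$. The assertion about $\ell$-weights follows from (3.2) and (2.2). $\square$

**Definition 3.4.** Introduce variables $y_k$ and put $\hat y_k=y_kA_k^{-1}$. The *refined $q$-character* of $L(g)$ is
$$
X_g=\xi^g\sum_eN_{g,e}\,\hat y^e.
$$
We call $L(g)$ *real* if $X_g^2=X_{2g}$.

Setting $y_k=1$ gives the ordinary $q$-character $\chi_q(L(g))$ whenever the resulting sum makes sense.

### 3.2 Products

**Proposition 3.5.** *For all $g,g'$ there are integers $c_e\ge0$, with $c_0=1$, such that*
$$
X_gX_{g'}=\sum_ec_e\,y^eX_{g+g'+\Omega e}. \tag{3.5}
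$$

*Proof.* *Step 1.* Put $\Psi^\tau(z)=\Psi^g(z)\Psi^{g'}(\tau z)$ for $\tau\in\mathbb C^\times$. If $\tau\notin q^{\mathbb Z}$, the proof of Proposition 3.3 applies to $\Psi^\tau$. The quiver is now two disjoint copies of $\Gamma$, supported on $q^{\mathbb Z}$ and $\tau q^{\mathbb Z}$.

A word of content $e\sqcup e'$ interleaves a word of content $e$ with one of content $e'$. Separate the two words and multiply by the sign of the interleaving. This defines a surjection $\mathcal P_{e\sqcup e'}\to\mathcal P_e\otimes\mathcal P_{e'}$, and the form (3.1) is the pullback of $\beta_g\otimes\beta_{g'}$. Its rank is therefore $N_{g,e}N_{g',e'}$.

*Step 2.* Let $K_n^\tau$ be the kernel of $\mathcal F_n\to L(\Psi^\tau)$. For an integer $R$, let $J_n^\tau\subset\mathcal F_n$ be spanned by the multiples of the polynomials
$$
\prod_{|r|\le R}(w_s-q^r)^R(w_s-\tau q^r)^R\qquad(1\le s\le n).
$$
By Remark 3.2, we can choose $R$ so that $J_n^\tau\subset K_n^\tau$ for all $\tau\notin q^{\mathbb Z}$. The monomials with exponents in $[0,2R(2R+1))$ span a finite-dimensional complement $E_n$ of $J_n^\tau$, for every $\tau\in\mathbb C^\times$. The projection onto $E_n$ depends continuously on $\tau$.

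By Step 1, the dimension of $K_n^\tau\cap E_n$ is constant for $\tau\notin q^{\mathbb Z}$. Grassmannians are compact, so we can choose a sequence $\tau\to1$ outside $q^{\mathbb Z}$ along which these subspaces converge for every $n$. Put
$$
K_n=J_n^1\oplus\lim(K_n^\tau\cap E_n).
$$
Equivalently, $K_n$ consists of the limits of sequences of elements of $K_n^\tau$ that stay in a finite-dimensional subspace of $\mathcal F_n$.

The matrix entries of the operators on $\mathcal F$ are Laurent polynomials in $\tau$. Hence $K=\bigoplus_nK_n$ is stable under $x^\pm$, $\phi^\pm$ and $p$ at $\tau=1$. The joint spectrum of the $p_{i,r}$ on $V=\mathcal F/K$, with multiplicities, is the limit of their joint spectra on $L(\Psi^\tau)$. So the generalized eigenspaces $V_e$ have dimensions
$$
\dim V_e=\sum_{e'+e''=e}N_{g,e'}N_{g',e''}.
$$

*Step 3.* Consider a nonzero subquotient of $V$ that is stable under all these operators. In its lowest degree, choose a joint eigenvector of the $p_{i,r}$, with eigenvalues given by some $e$. This vector is killed by the $x^+_{i,r}$. By (3.2), it is an eigenvector of the $\phi_i^\pm(z)$ with $\ell$-weight $\xi^{g+g'+\Omega e}$.

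It therefore generates a submodule with quotient $L(g+g'+\Omega e)$, in which all dimension vectors are shifted by $e$. Induction on the total dimension in degrees at most $n$ proves (3.5) up to degree $n$, for every $n$. $\square$

## 4 Multiplicities and quivers with potential

Let $J\subset I\times\mathbb Z$ be finite, and let $Q$ be the full subquiver of $\Gamma$ on $J$. Let $W$ be any potential on $Q$, that is, a possibly infinite linear combination of oriented cycles.

A *representation of $(Q,W)$* is a finite-dimensional nilpotent representation of $Q$ killed by the cyclic derivatives of $W$. Let $S_k$ be the simple representation at $k$. For a representation $M$ of $(Q,W)$, put
$$
g_k(M)=\dim\operatorname{Ext}^1(S_k,M)-\dim\operatorname{Hom}(S_k,M).
$$

**Theorem 4.1.** *Suppose that $g_k\ge g_k(M)$ for all $k\in J$. If $e$ is supported on $J$ and $N_{g,e}\neq0$, then $M$ has a subrepresentation of dimension vector $e$.*

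*Proof.* We write $\beta_g$ as an intersection form of compact cycles lying in one fiber of a function. Put
$$
n=\sum_ke_k,\qquad a_k=\dim\operatorname{Hom}(S_k,M),\qquad b_k=a_k+g_k.
$$

*Step 1.* Let $I_k$ be the injective hull of $S_k$ in the category of unions of representations of $(Q,W)$. Since $b_k\ge\dim\operatorname{Ext}^1(S_k,M)$, there is an exact sequence
$$
0\to M\to\bigoplus_kI_k^{a_k}\to\bigoplus_kI_k^{b_k}.
$$
For a representation $V$ of $(Q,W)$ we have $\operatorname{Hom}(V,I_k)=V_k^*$. So the morphisms $V\to M$ correspond to the families of linear maps $\alpha_k:V_k\to\mathbb C^{a_k}$ such that, for all $k$,
$$
\rho_k(V,\alpha):=\sum_\pi c_\pi\,\alpha_{\operatorname{end}(\pi)}V(\pi):V_k\to\mathbb C^{b_k}
$$
is zero. Here $\pi$ runs over the paths starting at $k$, and the $c_\pi$ are constant matrices.

We delete from $W$ and from the $\rho_k$ all paths of length greater than $n+1$. This changes no equation on nilpotent representations of dimension $n$.

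*Step 2.* Consider triples $(V,\alpha,\eta)$, where $V$ is any representation of $Q$ of dimension vector $e$, $\alpha$ is any family of maps $\alpha_k:V_k\to\mathbb C^{a_k}$, and $\eta_k:\mathbb C^{b_k}\to V_k$. Call a triple *stable* if no nonzero subrepresentation of $V$ lies in $\ker\alpha$.

The group $\prod_kGL(e_k)$ acts freely on the stable triples. The quotient $\mathcal N$ is a smooth quasi-projective variety [Ki]. It carries the regular function
$$
\mathcal W=\operatorname{tr}W(V)+\sum_k\operatorname{tr}\big(\rho_k(V,\alpha)\eta_k\big).
$$
Let $\mathcal N_0\subset\mathcal N$ be the closed subset where $V$ is nilpotent and $\eta=0$. Then $\mathcal W=0$ on $\mathcal N_0$.

At a critical point of $\mathcal W$ in $\mathcal N_0$, the cyclic derivatives of $W$ and all the $\rho_k$ vanish. Such a point gives a morphism $V\to M$, which is injective by stability. So it suffices to show that $\beta_g=0$ on $\mathcal P_e$ when $\mathcal W$ has no critical point in $\mathcal N_0$.

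*Step 3.* Let $\mathbf k$ be a word of content $e$. Let $\mathrm{Fl}_{\mathbf k}\to\mathcal N$ be the bundle of flags of graded subspaces
$$
0=V^0\subset V^1\subset\dots\subset V^n=V
$$
in which $\mathcal L_s=V^s/V^{s-1}$ is a line at the vertex $k_s$. Put $u_s=-c_1(\mathcal L_s)$.

Let $Z_{\mathbf k}\subset\mathrm{Fl}_{\mathbf k}$ be the locus where $\eta=0$ and every arrow maps $V^s$ into $V^{s-1}$ for all $s$. The projection $\iota_{\mathbf k}:Z_{\mathbf k}\to\mathcal N$ is proper, and its image lies in $\mathcal N_0$.

The variety $\mathrm{Fl}_{\mathbf k}$ is the quotient of the stable triples by a Borel subgroup, and $Z_{\mathbf k}$ comes from an invariant linear subspace. So $Z_{\mathbf k}$ is smooth, and its class is the Euler class of the quotient representation. This representation has one weight $\mathcal L_t^*\otimes\mathcal L_s$ for each arrow $k_t\to k_s$ with $t<s$, and the weight $\mathcal L_s$ with multiplicity $b_{k_s}$. Thus
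$$
[Z_{\mathbf k}]=\pm\Delta_{\mathbf k}\prod_su_s^{b_{k_s}}.
$$
Put $D_{\mathbf l}=\prod_{t<s,\ l_t=l_s}(u_s-u_t)$. The push-forward formula for flag bundles gives
$$
\iota_{\mathbf l}^*\,\iota_{\mathbf k*}f=\pm\frac{\prod_su_s^{b_{l_s}}}{D_{\mathbf l}}\sum_{\sigma:\ l_{\sigma(s)}=k_s}\operatorname{sgn}(\sigma)\,\sigma(f\Delta_{\mathbf k}). \tag{4.1}
$$
The right side is a polynomial, by antisymmetry.

*Step 4.* For nilpotent $V$, stability means that for each vertex $l$ the map
$$
V_l\to\mathbb C^{a_l}\oplus\bigoplus_{l\to l'}V_{l'} \tag{4.2}
$$
is injective. Let $\mathcal E$ be the cokernel of (4.2) over $Z_{(l_1,\dots,l_{n-1})}$, for $l=l_n$. Extending a stable $V^{n-1}$ to a stable $V^n$ amounts to choosing a line $\mathcal L_n\subset\mathcal E$. So $Z_{\mathbf l}=\mathbb P(\mathcal E)$, and by induction $Z_{\mathbf l}$ is compact.

The push-forward of a polynomial $H$ along this projective bundle is the coefficient of $u_n^{-1}$ in the expansion at $u_n=\infty$ of
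$$
\frac{H\prod_{t<n,\ l_t=l_n}(u_n-u_t)}{u_n^{a_{l_n}}\prod_{t<n}(u_n-u_t)^{\nu(l_n,l_t)}}.
$$
This also holds for $\mathcal E=0$, where both classes vanish. By induction,
$$
\int_{Z_{\mathbf l}}H=\operatorname{Res}\ \frac{H\,D_{\mathbf l}}{\Delta'_{\mathbf l}\prod_su_s^{a_{l_s}}},
$$
including the case where $Z_{\mathbf l}$ is empty. Combining this with (4.1) and $g_k=b_k-a_k$, we obtain
$$
\beta_g\big((\mathbf l,h),(\mathbf k,f)\big)=\pm\int_{Z_{\mathbf l}}h\cdot\iota_{\mathbf l}^*\,\iota_{\mathbf k*}f. \tag{4.3}
$$

*Step 5.* Suppose that $\mathcal W$ has no critical point in $\mathcal N_0$. Run the gradient flow of $\operatorname{Re}\mathcal W$, for any Riemannian metric, for a short time. It moves the compact set $\iota_{\mathbf l}(Z_{\mathbf l})$ into $\{\operatorname{Re}\mathcal W>0\}$. Hence $\iota_{\mathbf l}$ is homotopic to a map into $\mathcal N\setminus\mathcal N_0$.

The class $\iota_{\mathbf k*}f$ restricts to zero on $\mathcal N\setminus\mathcal N_0$. Therefore (4.3) vanishes. $\square$

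## 5 Simple modules from cluster algebras

### 5.1 Facts on cluster algebras

Keep the finite quiver $Q$ on $J$. In Sections 5.1 and 5.2 we set $y_k=0$ and $\xi_k=1$ for $k\notin J$. We denote the resulting truncation of $X_g$ by $X_g^J$. It depends only on $g|_J\in\mathbb Z^J$, and (3.5) remains valid for the truncations.

Consider the cluster algebra of $Q$ with initial cluster $(\xi_k)_{k\in J}$ and principal coefficients $(y_k)_{k\in J}$. Its initial $\hat y$-variables are the $\hat y_k$ of Definition 3.4. We use four known results.

**(C1)** Every cluster monomial is a Laurent polynomial with nonnegative coefficients in any given cluster and the $y_k$ [LS, GHKK].

**(C2)** Every cluster monomial has the form $\xi^gF(\hat y)$, where $F$ is a polynomial with constant term $1$. The $g$-vectors of a cluster form a basis of $\mathbb Z^J$. The $c$-vectors of a seed also form a basis, and each is nonnegative or nonpositive [FZ, DWZ, NZ].

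**(C3)** For every cluster monomial $\xi^gF(\hat y)$ there are a potential $W$ and a representation $M$ of $(Q,W)$ such that
$$
F=\sum_e\chi(\operatorname{Gr}_eM)\,y^e,\qquad g_k\ge g_k(M).
$$
Here $\operatorname{Gr}_eM$ is the variety of subrepresentations of dimension vector $e$.

This is [DWZ, Theorem 5.1], applied to direct sums. In the notation there, $g_k$ equals $\dim\ker\gamma_k-\dim M_k$ plus the dimension of the decoration at $k$. Moreover, $\operatorname{Hom}(S_k,M)=\ker\beta_k$ and $\operatorname{Ext}^1(S_k,M)=\ker\gamma_k/\operatorname{im}\beta_k$, which gives the inequality.

**(C4)** An element that is a Laurent polynomial in the initial seed and in all adjacent seeds is a Laurent polynomial in every seed, with the $y_k$ inverted. This is [BFZ, Corollary 1.9]; the extended exchange matrix has full rank because the coefficients are principal.

### 5.2 Cluster monomials and truncated $q$-characters

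**Lemma 5.1.** *Let $\zeta=\xi^gF(\hat y)$ be a cluster monomial. Every $e$ supported on $J$ with $N_{g,e}\ne0$ lies in the Newton polytope of $F$. Consequently $X_g^J$ is a Laurent polynomial, and there is a constant $K$ such that*
$$
X_g^J\le K\zeta\quad\text{for all positive real values of the }\xi_k\text{ and }y_k.
$$

*Proof.* Take $M$ as in (C3). Let $e$ be a vertex of the convex hull of the dimension vectors of subrepresentations of $M$. If two subrepresentations $U,U'$ have dimension vector $e$, then the dimension vectors of $U+U'$ and $U\cap U'$ add up to $2e$. Both must equal $e$, so $U=U'$. (This argument is standard; see [BKT].)

Thus $y^e$ occurs in $F$ for each such vertex, and the first assertion follows from Theorem 4.1. Every monomial of $X_g^J$ is then a weighted geometric mean of monomials of $\zeta$. The inequality follows from (C1). $\square$

We call a seed *good* if each of its cluster monomials equals $X_g^J$, where $g$ is the $g$-vector of that monomial.

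**Lemma 5.2.** *Let $\Sigma$ be a good seed. Let $\zeta$ be a cluster monomial of any seed, with $g$-vector $g$. Then $X_g^J$ is a Laurent polynomial in the cluster of $\Sigma$ and the $y_k$. In these variables its Newton polytope is contained in that of $\zeta$.*

*Proof.* For $g'\in\mathbb Z^J$, let $\langle g'\rangle$ be the Laurent monomial in the cluster of $\Sigma$ with $g$-vector $g'$. By (C2), it is $\xi^{g'}$ times a power series in $\hat y$ with constant term $1$. So there is a unique formal expansion
$$
X_g^J=\sum_ea_e\,y^e\langle g+\Omega e\rangle. \tag{5.1}
$$

Fix $e$. As in [HL1, Section 2], we multiply by a large cluster monomial. Choose $g'$ such that $\langle g'\rangle$ and all $\langle g+g'+\Omega e'\rangle$ with $0\le e'\le e$ are cluster monomials. Since $\Sigma$ is good, Proposition 3.5 gives
$$
X_g^J\,\langle g'\rangle=\sum_{e'}c_{e'}\,y^{e'}X^J_{g+g'+\Omega e'},\qquad c_{e'}\ge0. \tag{5.2}
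$$
For $e'\le e$ the corresponding term is $c_{e'}y^{e'}\langle g+g'+\Omega e'\rangle$. Comparing with (5.1) modulo the monomials $y^{e'}$ with $e'\not\le e$, we get $a_e=c_e\ge0$.

All terms in (5.2) have nonnegative coefficients in $\xi$ and $y$, and the left side is a Laurent polynomial. Together with Lemma 5.1, this gives
$$
a_e\,y^e\langle g+\Omega e\rangle\le X_g^J\le K\zeta
$$
for all positive values of $\xi$ and $y$.

Mutations are bijections of the positive orthant. So the inequality holds for all positive values of the cluster of $\Sigma$ and of $y$. A monomial that is bounded on the positive orthant by a Laurent polynomial has its exponent in the Newton polytope of that polynomial. Hence every nonzero term of (5.1) lies in the Newton polytope of $\zeta$. In particular, the sum is finite. $\square$

**Theorem 5.3.** *Let $C$ be any symmetrizable generalized Cartan matrix, and let $J\subset I\times\mathbb Z$ be finite. Every cluster monomial of $Q$ equals $X_g^J$, where $g$ is its $g$-vector.*

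*Proof.* We show that every seed is good.

*Step 1.* A cluster monomial of the initial seed has $F=1$. So the initial seed is good by Lemma 5.1.

A cluster monomial of the seed obtained by one mutation at $k$ has $g_k=-n$ and $F=(1+y_k)^n$ for some $n\ge0$. So this seed is good by Lemma 5.1 and Remark 3.2(4).

By Lemma 5.2 and (C4), it follows that $X_g^J$ is a Laurent polynomial in every seed whenever $g$ is the $g$-vector of a cluster monomial.

*Step 2.* Let $\Sigma$ be good, and let $\Sigma'$ be adjacent to it. Let $\zeta$ be a cluster monomial of $\Sigma'$ with $g$-vector $g$. By the exchange relation and (C2),
$$
\zeta=m\,(1+\omega)^n
$$
for some $n\ge0$. Here $m$ is a Laurent monomial in the cluster of $\Sigma$. The factor $\omega$ is $y^c$ times a Laurent monomial in the variables common to $\Sigma$ and $\Sigma'$, where $c\ge0$ is a primitive vector.

In the seed $\Sigma$, the Newton polytope of $\zeta$ is therefore a segment. By Lemma 5.2,
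$$
X_g^J=m\,G(\omega)
$$
for a polynomial $G$ of degree at most $n$. Setting $y=0$ shows that $G(0)=1$.

In the seed $\Sigma'$, both $\zeta$ and $\omega$ are Laurent monomials. By Step 1, the quotient $X_g^J/\zeta=G(\omega)/(1+\omega)^n$ is a Laurent polynomial in that seed. So $(1+\omega)^n$ divides $G(\omega)$. Comparing degrees and constant terms gives $G(\omega)=(1+\omega)^n$. Thus $X_g^J=\zeta$, and $\Sigma'$ is good. $\square$

### 5.3 The cluster algebra of $\Gamma$

Let $\mathcal A(\Gamma)$ be the cluster algebra of $\Gamma$ with initial cluster $(\xi_k)$ and trivial coefficients. Its seeds are those reached by finitely many mutations.

**Theorem 5.4.** *Let $C$ be any symmetrizable generalized Cartan matrix. Every cluster monomial of $\mathcal A(\Gamma)$ is the $q$-character of a finite-dimensional real simple module over a shifted quantum affinization of type $C$. This module is $L(g)$, where $g$ is the $g$-vector of the cluster monomial.*

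*Proof.* With principal coefficients, the cluster monomial has the same expression $\xi^gF(\hat y)$ for all sufficiently large finite sets $J$. Theorem 5.3, applied to all these sets, gives $X_g=\xi^gF(\hat y)$.

So $L(g)$ is finite-dimensional, and setting $y=1$ gives its $q$-character. The square of a cluster monomial is a cluster monomial, so $X_g^2=X_{2g}$. $\square$

**Example 5.5.** One mutation at $(i,r)$ gives a two-dimensional module $L$ with
$$
\chi_q(L)\,\xi_{i,r}=\prod_{j:\,B_{ij}\ne0}\xi_{j,r-B_{ij}}+\prod_{j:\,B_{ij}\ne0}\xi_{j,r+B_{ij}}.
$$
For $\mathfrak{sl}_2$ this is Baxter's relation. By Theorem 5.4, every further exchange relation is likewise a relation among simple modules, and each of the two terms on its right side is again a simple $q$-character.

## 6 T-systems and Grothendieck ring

In this section we assume:
$$
\text{if } C_{ij}<-1,\text{ then } C_{ji}=-1. \tag{6.1}
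$$
Such matrices are called *strongly symmetrizable* in [HN]. They include all tamely laced matrices [KNS], and all matrices of finite or affine type except $A_1^{(1)}$. Write $i\sim j$ if $C_{ij}<0$. Under (6.1) we have $B_{ij}=-\max(d_i,d_j)$ for $i\sim j$.

### 6.1 The ring $R^-$

A monomial in the $Y_{i,s}^{\pm1}$ is *dominant* if its exponents are nonnegative. The simple $U_q(\hat{\mathfrak g})$-module $L(m)$ with highest monomial $m$ is integrable exactly when $m$ is dominant [H1].

As in the ring $R'(C)$ of [KNS], we identify simple modules with the same Drinfeld polynomials. We multiply classes by the fusion product, which corresponds to multiplying $q$-characters [H1, H2].

**Definition 6.1.** Let $R^-$ be the $\mathbb Z$-span of the classes $[L(m)]$, where $m$ runs over the dominant monomials in the $Y_{i,s}$ with $s\le0$. The *height* of a vertex $(i,r)$ is $r+d_i$. Let $\Gamma^-$ be the full subquiver of $\Gamma$ on the vertices of height at most $0$.

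By (2.2) and (6.1),
$$
A_{i,r}^{-1}=Y_{i,r-d_i}^{-1}Y_{i,r+d_i}^{-1}\times\big(\text{a product of }Y_{j,s}\text{ with }j\sim i,\ |s-r|<d_i\big). \tag{6.2}
$$
Looking at the largest index shows that the $A_k$ are multiplicatively independent. So we may set $y=1$ in (3.5). We order monomials by declaring $mA_k^{-1}<m$.

For classes in $R^-$, the constituents in (3.5) are integrable, because their weight multiplicities are bounded by those of the product. So their highest monomials are dominant.

Let $m$ be as in Definition 6.1, and suppose that $m\prod_kA_k^{-e_k}$ is dominant. Considering the largest and smallest indices in (6.2), we see that $e$ is supported in a finite part of $\Gamma^-$ depending only on $m$. Descending induction on the height then bounds each $e_k$. So there are only finitely many such $e$. It follows that $R^-$ is a ring, and by triangularity it is generated by the classes $[L(Y_{i,s})]$ with $s\le0$.

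Define $\chi^-[L(m)]$ from the refined $q$-character by setting

- $y_k=1$ for $k\in\Gamma^-$;
- $y_k=0$ and $\xi_k=1$ for $k\notin\Gamma^-$.

This identifies the Laurent monomials in the $Y_{i,s}$ ($s\le0$) with those in the $\xi_k$ ($k\in\Gamma^-$), through
$$
\xi_{i,r}=Y_{i,r+d_i}Y_{i,r+3d_i}\cdots, \tag{6.3}
$$
where only indices at most $0$ are kept. The map $\chi^-$ is multiplicative by (3.5). It is injective because $\chi^-[L(m)]$ has highest monomial $m$.

**Theorem 6.2.** *Assume (6.1).*

(1) *The map $\chi^-$ is a ring isomorphism from $R^-$ onto the cluster algebra $\mathcal A(\Gamma^-)$ with trivial coefficients.*

(2) *Every cluster monomial is the image of the class of a real simple integrable module. In particular, any fusion product of modules from one cluster is simple.*

(3) *Every Kirillov–Reshetikhin module in $R^-$ corresponds to a cluster variable.*

(4) *Every simple class in $R^-$ is a Laurent polynomial with nonnegative coefficients in each cluster.*

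### 6.2 Proof of Theorem 6.2

*Proof of (2).* Let $\zeta$ be a cluster monomial with $g$-vector $g$. Apply Theorem 5.3 to all large finite subsets of $\Gamma^-$. This gives
$$
\zeta=\sum_eN_{g,e}\,\xi^{g+\Omega e},
$$
where $e$ is supported on $\Gamma^-$, and the sum is finite. It remains to show that $\xi^g$ is dominant.

Put $c_n=(i,r-2nd_i)$. By (6.3), the exponent of $Y_{i,r+d_i}$ in $\xi^g$ is $\sum_{n\ge0}g_{c_n}$. Suppose that it is negative. After lowering $r$ we may assume that all partial sums $G_n=g_{c_0}+\dots+g_{c_{n-1}}$, $n\ge1$, are negative.

In (3.1), take $\mathbf k=\mathbf l=(c_0,\dots,c_{n-1})$, $f=1$ and $h=u_n^{-1-G_n}$. Then $\Delta_{\mathbf k}=1$ and $\Delta'_{\mathbf l}=\prod_{s<n}(u_{s+1}-u_s)$. Expanding the geometric series shows that the residue is $1$. So infinitely many $N_{g,e}$ are nonzero, which is a contradiction.

*Proof of (3).* We adapt the mutation sequence of [HL2]. Let $\kappa\le0$. Let $S$ consist of all vertices of height less than $\kappa$ and some of height $\kappa$, and let $\Gamma_S$ be the full subquiver on $S$. For $k=(i,r)\in S$, put
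$$
m_k=\prod_{n\ge0,\ (i,r+2nd_i)\in S}Y_{i,r+(2n+1)d_i}.
$$
Put $m_k=1$ for $k\notin S$. By (6.2), the formula (2.2) for $A_k^{-1}$ with $k\in S$ remains true when each $\xi_l$ is replaced by $m_l$.

Suppose that we have a seed with quiver $\Gamma_S$ whose variables have highest monomials $m_k$. The initial seed is of this form. Choose $c_0=(i,r)\in S$ of height $\kappa$, and put
$$
c_n=(i,r-2nd_i),\qquad p^j_n=(j,r-2nd_i+B_{ij})\quad(j\sim i).
$$
Since $d_j\le|B_{ij}|<d_i+d_j$, these vertices belong to $S$ exactly when $n\ge0$. Below we omit vertices with negative index. The arrows at $c_n$ are
$$
c_{n+1}\to c_n\to c_{n-1},\qquad p^j_{n+C_{ij}}\to c_n\to p^j_n.
$$

Mutate at $c_0,c_1,c_2,\dots$ in this order. By induction on $n$, the following holds just before the mutation at $c_n$:

- the arrows into $c_n$ come from $c_{n-1}$ and $c_{n+1}$;
- the arrows out of $c_n$ go to the $p^j_{n-l}$ with $j\sim i$ and $0\le l<-C_{ij}$.

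Indeed, the mutation at $c_n$ adds the arrows $c_{n\pm1}\to p^j_{n-l}$. At $c_{n+1}$, one of them cancels $p^j_{n+1+C_{ij}}\to c_{n+1}$, which gives the assertion for $n+1$. At $c_{n-1}$, cancellation leaves $p^j_{n+C_{ij}}\to c_{n-1}\to p^j_n$. No arrows are created among the $p^j_l$. So the whole sequence produces $\Gamma_{S\setminus\{c_0\}}$, once $c_{n-1}$ is renamed $c_n$.

We claim that the new variable at $c_n$ has highest monomial $m_{c_{n+1}}/m_{c_0}$. Assume this for $c_{n-1}$. In the exchange relation at $c_n$, the ratio of the highest monomials of the outgoing and incoming terms is
$$
\frac{m_{c_0}}{m_{c_n}m_{c_{n+1}}}\prod_{j\sim i}\ \prod_{0\le l<-C_{ij}}m_{p^j_{n-l}}=A_{c_0}^{-1}\cdots A_{c_n}^{-1}.
$$
So the incoming term is the higher one, and the claim follows.

We have obtained a seed of the same form for $S\setminus\{c_0\}$, and we can repeat the procedure. Each mutation changes the seed only within a bounded range of heights. Thus any given variable is reached by finitely many mutations, by stopping each sequence far enough down.

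Every Kirillov–Reshetikhin monomial in the $Y_{i,s}$, $s\le0$, occurs as some $m_k$. Together with (2), this proves (3).

*Proof of (1) and (4).* By (2), $\mathcal A(\Gamma^-)\subset\chi^-(R^-)$. By (3), the generators $[L(Y_{i,s})]$ map to cluster variables. This gives the other inclusion and proves (1).

For (4), multiply a simple class by a monomial in the given cluster that clears its denominator. The result is a nonnegative combination of simple classes. It is also a polynomial in the cluster, whose monomials are distinct simple classes. So its coefficients are nonnegative. $\square$

**Remark 6.3.** The exchange relations used in the proof of (3) read, in $R^-$,
$$
[L(m_{c_n})]\,[L(m_{c_{n+1}}/m_{c_0})]=[L(m_{c_n}/m_{c_0})]\,[L(m_{c_{n+1}})]+\prod_{j\sim i}\ \prod_{0\le l<-C_{ij}}[L(m_{p^j_{n-l}})].
$$
For tamely laced $C$ these are the relations of the T-system $\mathbb T(C)$ of [H2, KNS]. The proof does not assume them.

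### 6.3 Concluding remarks

Theorems 5.3 and 5.4 require no condition on $C$ beyond symmetrizability. Condition (6.1) is used only to pass to unshifted integrable modules and to reach the Kirillov–Reshetikhin modules by mutations. Without it, we do not determine which Kirillov–Reshetikhin modules are cluster variables.

Hernandez and Leclerc also conjectured a converse: every real simple module gives a cluster monomial. That statement is not proved here.
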